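# Assouad–Nagata dimension of lattices in connected Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected Lie group, $K$ a maximal compact subgroup and $H$ a closed subgroup of finite covolume. We show that $H$, with a word metric, has asymptotic Assouad–Nagata dimension $\dim(G/K)-q$, where $q$ is the $\mathbb Q$-rank of $H$. The case $H=G$ is a theorem of Higes and Peng. The main steps are the non-uniform lattices of higher rank and of rank one. It follows that the Assouad–Nagata dimension of a virtually torsion-free lattice is its virtual cohomological dimension. We also compute the dimension of every finitely generated $S$-arithmetic group over a number field, and show that the hypothesis of finite covolume cannot be dropped.

**Contents**

1. Introduction
2. Dimension of extensions and distorted subgroups
3. Assouad–Nagata dimension and bounded cochains
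4. Sparse skeleta of symmetric spaces
5. Assouad–Nagata dimension of arithmetic lattices
6. Assouad–Nagata dimension of rank one lattices
7. Assouad–Nagata dimension of subgroups of finite covolume

## 1. Introduction

The asymptotic Assouad–Nagata dimension $\operatorname{asdim}_{AN}$ of a metric space is the least $m$ such that, for every large $s$, the space has a cover of multiplicity $m+1$, Lebesgue number $s$ and mesh $O(s)$. Without the linear bound on the mesh one gets Gromov's asymptotic dimension. The linear bound yields Lipschitz extension theorems and snowflake embeddings into products of trees [LS]. It may fail for every $m$ in a group of small asymptotic dimension [BDL].

Carlsson and Goldfarb [CG] showed that a connected Lie group $G$ with maximal compact subgroup $K$ has asymptotic dimension $\dim(G/K)$. Higes and Peng [HP] obtained the same value with linear control. This settles the cocompact lattices.

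For non-uniform lattices the literature gives only estimates. Ji [Ji] proved $\dim X-q\le\operatorname{asdim}\Gamma\le\dim X$ for an arithmetic lattice of $\mathbb Q$-rank $q$ with symmetric space $X$. For irreducible lattices of higher rank, [HP] and [LMR] give $\operatorname{asdim}_{AN}\Gamma\le\dim X$. In rank one the lattice is distorted in $X$, and finiteness of $\operatorname{asdim}_{AN}\Gamma$ follows from work of Hume [Hu]. These results do not determine the Assouad–Nagata dimension of $SL_3(\mathbb Z)$.

Our main result, Theorem 7.3, extends the theorem of Higes and Peng to every closed subgroup $H$ of finite covolume in every connected Lie group:
$$\operatorname{asdim}_{AN}H=\dim(G/K)-q(H).$$
Here $q(H)$ is the $\mathbb Q$-rank, which vanishes exactly when $H$ is cocompact. Thus $SL_n(\mathbb Z)$, $Sp_{2g}(\mathbb Z)$ and $\mathbb Z^n\rtimes SL_n(\mathbb Z)$ have Assouad–Nagata dimension $n(n-1)/2$, $g^2$ and $n(n+1)/2$.

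Theorem 7.5 gives the corresponding formula for all finitely generated $S$-arithmetic subgroups of linear algebraic groups over number fields. One might hope for linear control in every compactly generated closed subgroup of a Lie group, but Example 7.6 shows that this fails in $SL_2(\mathbb R)^2$.

The difficulty is to remove $q$ dimensions while keeping the control linear. As in Dranishnikov's work [Dr], one dimension can be removed when an obstruction cocycle has a bounded integral primitive. A ball of radius $T$ contains exponentially many cells, so a primitive built at scale $1$ may be exponentially large at scale $T$.

We first build a primitive of polynomial size on the $T$-neighbourhood of the lattice. For this we deform the skeleton of $X$ below the rank so that every $T$-ball meets boundedly many of its simplices, and then push it into the cusps. The deformation uses the random chambers and iterated apartments of Leuzinger and Young [LY] (see also [Yo]), together with the Lovász local lemma.

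Next, the horospherical flow contracts volumes above the rank exponentially (compare [Le]). This turns our primitive into a bounded real one at scale $T$, which we round to an integral one (compare [CDMW]). In rank one the primitive comes instead from a flow to infinity of the kind used by Block and Weinberger [BW].

Section 2 collects general facts, and Section 3 contains the criterion for lowering the dimension. Section 4 constructs the sparse skeleta. Sections 5 and 6 treat arithmetic lattices and rank one lattices. The main theorem and its consequences are in Section 7.

## 2. Dimension of extensions and distorted subgroups

The letter $C$ denotes constants that are independent of the scale and may change from line to line. Compactly generated groups carry word metrics. The *$s$-components* of a set are its classes under chains with steps shorter than $s$.

**Definition 2.1.** We write $\operatorname{asdim}_{AN}Y\le m$ if, for all large $s$, the space $Y$ is a union of $m+1$ sets whose $s$-components have diameter at most $Cs$. Equivalently [LS], for all large $s$ it has a cover of multiplicity at most $m+1$, Lebesgue number at least $s$ and mesh at most $Cs$.

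This dimension is a quasi-isometry invariant and is at least $\operatorname{asdim}$. It is monotone under inclusion and subadditive under products.

**Proposition 2.2.**

1. $\operatorname{asdim}_{AN}(Y,\log(1+d))\le\operatorname{asdim}_{AN}(Y,d)$.
2. Let $Y\to Z$ be coarsely Lipschitz. Suppose that the preimage of each ball of radius $s\ge1$ lies within $Cs$ of an isometric copy of a fixed space $F$. Then $\operatorname{asdim}_{AN}Y\le\operatorname{asdim}_{AN}F+\operatorname{asdim}_{AN}Z$.
3. If $E$ is a closed normal subgroup of a compactly generated group $H$, then $\operatorname{asdim}_{AN}H\le\operatorname{asdim}_{AN}(E,d_H)+\operatorname{asdim}_{AN}H/E$.

*Proof.* For (1), use the cover at scale $e^s$. Part (2) is the Hurewicz theorem [BDLM, Theorem 7.2 and Proposition 3.7], and (3) is a special case; see [HP, §3]. ∎

**Theorem 2.3** [HP]. *If $G$ is a connected Lie group with maximal compact subgroup $K$, then $\operatorname{asdim}_{AN}G=\dim(G/K)$.*

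The lower bounds come from the following standard fact.

**Lemma 2.4.** *Suppose that $H$ acts properly and cocompactly on a finite-dimensional contractible locally compact polyhedron $Z$ with $H^m_c(Z;\mathbb Z)\neq0$. Then $\operatorname{asdim}H\ge m$.*

*Proof.* Otherwise $Z$ has a locally finite, uniformly bounded open cover whose nerve has dimension less than $m$. Since $Z$ is uniformly contractible, the map to the nerve has a left inverse up to proper homotopy. Hence $H_c^m(Z;\mathbb Z)=0$. ∎

A vector $v$ in a representation of a group is *contracted* if $\lambda^jv\to0$ as $j\to\infty$ for some element $\lambda$ of the group.

**Lemma 2.5.** *Work over a local field of characteristic zero.*

1. *A finite-dimensional irreducible representation with unbounded image is spanned by contracted vectors.*
2. *Let the unipotent group $E$ be closed and normal in a compactly generated group $H$. If its Lie algebra $\mathfrak e$ is generated by contracted vectors, then $|\exp v|_H\le C\log(2+\|v\|)$ for all $v\in\mathfrak e$.*
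3. *If moreover $E$ is real and $|\exp v|_H\ge C^{-1}\log\|v\|-C$, then $\operatorname{asdim}_{AN}(E,d_H)\le\dim E$.*

*Proof.* (1) The span of the contracted vectors is invariant. If it is zero, all eigenvalues have absolute value one, so the traces are bounded. The trace form on the simple algebra spanned by the image is nondegenerate, so the image is bounded.

(2) If $v$ is contracted by $\lambda$, conjugation by a power of $\lambda$ shows that $\exp(tv)$ has length $O(\log(2+|t|))$. Fix finitely many contracted generators $v_i$. Descending the lower central series with iterated commutators, we write any $\exp v$ as a product of boundedly many elements $\exp(tv_i)$, with $|t|$ polynomially bounded in $\|v\|$.

(3) On $E$ the metric $d_H$ is quasi-isometric to $\log(1+d_E)$. Apply Proposition 2.2(1) and Theorem 2.3. ∎

## 3. Assouad–Nagata dimension and bounded cochains

In Sections 3–6, $X$ is a symmetric space of noncompact type, of dimension $n$ and rank $r$, with base point $o$. Fix a smooth triangulation $\mathcal T$ of $X$ invariant under some torsion-free cocompact lattice.

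Let $Y\subset X$ be closed and nonempty, and let $\rho$ be either the constant $1$ or the function $e^{d(\cdot,Y)}$. Multiplying the length element by $\rho$ gives a metric $d_\rho$ and volumes $\operatorname{vol}^\rho$. Volumes of maps are counted with multiplicity.

In both cases $\rho\le1+d_\rho(\cdot,Y)$. So a simplex of $\mathcal T$ at $d_\rho$-distance $O(T)$ from $Y$ has $d_\rho$-diameter $O(T)$. Let $\Omega_T$ be the union of the closed simplices meeting $\{d_\rho(\cdot,Y)\le T\}$.

**Definition 3.1.** Let $m\ge2$. The pair $(Y,\rho)$ is *$m$-reducible* if there is a constant $A_0\ge 1$ such that, for every large $T$, the following hold for some $M=M(T)\ge1$.

**(a)** Let $\Sigma$ be a simplicial complex of dimension at most $m$. Assign points $y_v\in Y$ to its vertices, adjacent vertices being at $d_\rho$-distance at most $T/A_0$. Then there is a map $j:\Sigma\to X$, Lipschitz on simplices, such that for every $l$-simplex $\sigma$:

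- $j(\sigma)$ lies within $d_\rho$-distance $T$ of $y_v$ for each vertex $v$ of $\sigma$;
- $\operatorname{vol}^\rho_l(j|_\sigma)\le A_0T^l$;
- if $l=m-1$, then $\operatorname{vol}_l(j|_\sigma)\le A_0/M$.

**(b)** Every integral $m$-cocycle $c$ on $\mathcal T$ with $\|c\|_\infty\le1$ has an integral primitive $w$ on $\Omega_T$ with $\|w\|_\infty\le M$, supported within $d_\rho$-distance $A_0T$ of the support of $c$.

**Proposition 3.2.** *If $(Y,\rho)$ is $m$-reducible and $\operatorname{asdim}_{AN}(Y,d_\rho)\le m$, then $\operatorname{asdim}_{AN}(Y,d_\rho)\le m-1$.*

*Proof.* Fix a large $T$. Cover $Y$ with multiplicity at most $m+1$, mesh at most $T/(2A_0)$ and Lebesgue number at least $T/C$. Let $\Sigma$ be the nerve. The barycentric map $\psi:Y\to\Sigma$ is $C/T$-Lipschitz for the $\ell^1$ metric. Choose a point $y_v$ in each member $v$, and take $j$ from (a).

Put $R=\lambda T$, where the constant $\lambda$ is fixed below. Partition $Y$ into sets $Y_0,\dots,Y_m$ whose $10R$-components have diameter at most $CR$. The points of $Y_i$ have *colour* $i$.

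*Step 1: three maps to a simplex.* Let $\Delta$ be the $m$-simplex whose vertices are the colours. Let $[\Delta]$ be its fundamental cochain and $\omega$ its volume form of integral $1$.

Give a vertex $v$ of $\Sigma$ the colour of $y_v$, and a vertex of $\mathcal T$ the colour of a nearest point of $Y$. This defines simplicial maps $f_\Sigma:\Sigma\to\Delta$ and $f_X:X\to\Delta$. Let $w$ be the primitive of $c=f_X^*[\Delta]$ given by (b). Define a third map $f:\Omega_T\to\Delta$ by taking barycentric coordinates proportional to $\max(0,R-d_\rho(\cdot,Y_i))$.

For a simplex $\sigma$ of $\Sigma$, let $\Delta(\sigma)$ be the face spanned by the colours $i$ with $d_\rho(y_v,Y_i)\le2R$ for some vertex $v$ of $\sigma$. The simplices with $\Delta(\sigma)\ne\Delta$ form a subcomplex $\Sigma_0$. Let $\Omega'\subset\Omega_T$ be the union of the simplices meeting $j(\Sigma_0)$. If $\lambda$ is large, independently of $T$, then:

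1. $f$ is well defined and $C/T$-Lipschitz for $d_\rho$, hence $C$-Lipschitz on simplices for $d$;
2. $\Delta(\sigma)$ contains $f_\Sigma(\sigma)$, $f(j\sigma)$, and $f_X(\tau)$ for every simplex $\tau$ meeting $j(\sigma)$;
3. $w$ vanishes on $\Omega'$.

The first two statements are immediate. For the third, suppose that $w$ is nonzero on a face of a simplex meeting $j(\sigma)$. Then some simplex of $\mathcal T$ carrying all colours lies within $O(T)$ of $j(\sigma)$. So every $Y_i$ comes within $O(T)$ of $j(\sigma)$, and $\Delta(\sigma)=\Delta$.

*Step 2: a bounded real primitive.* We use integral Lipschitz singular chains. There is a chain homotopy $h$, with $h\sigma$ supported in $\Delta(\sigma)$, such that
$$\partial h\sigma+h\partial\sigma=f_Xj\sigma-f_\Sigma\sigma,\qquad \operatorname{vol}(h\sigma)\le C\ \text{ if }\dim\sigma=m-1.$$
It is the sum of two chain homotopies. The first goes from $f_\Sigma$ to $fj$ and is built inductively by coning in $\Delta(\sigma)$. Its volumes are bounded because those of the chains $fj\sigma$ are, by (a) and statement 1. The second is the straight-line homotopy from $fj$ to $f_Xj$, whose volume on $\sigma$ is at most $C\operatorname{vol}(j|_\sigma)$.

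Let $W$ be the Whitney form of $w$ on $\Omega_T$. It has norm at most $CM$, integrates to $w$ on simplices, vanishes on $\Omega'$, and satisfies $dW=f_X^*\omega$. Define a real $(m-1)$-cochain on $\Sigma$ by
$$b(\sigma)=\int_{j\sigma}W-\int_{h\sigma}\omega .$$
Then $\|b\|_\infty\le C$ by (a), $b$ vanishes on $\Sigma_0$, and Stokes' formula gives $\delta b=f_\Sigma^*[\Delta]$.

*Step 3: rounding.* We claim that $b(z)\in\mathbb Z$ for every integral relative $(m-1)$-cycle $z$ of $(\Sigma,\Sigma_0)$. Write $jz=z'+\partial y+y'$, with $z'$ a simplicial chain of $\Omega_T$, $y$ a chain in $\Omega_T$ and $y'$ a chain in $\Omega'$. Then
$$b(z)=w(z')+\int_{f_Xy-hz}\omega,$$
$$\partial(f_Xy-hz)=f_\Sigma z+h\partial z-f_Xz'-f_Xy'.$$
This boundary lies in $\partial\Delta$. So the integral is a degree, which proves the claim.

Since $\mathbb R/\mathbb Z$ is divisible, $b$ is therefore a relative coboundary modulo $\mathbb Z$. That is, there is an $(m-2)$-cochain $t$ with values in $[0,1)$, vanishing on $\Sigma_0$, such that $b'=b-\delta t$ is integral. The cochain $b'$ is bounded by $C$, vanishes on $\Sigma_0$, and satisfies $\delta b'=f_\Sigma^*[\Delta]$.

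*Step 4: the new cover.* We construct $g:\Sigma\to\partial\Delta$ as in [Dr, §3]. Put $g=f_\Sigma$ on $\Sigma_0\cup\Sigma^{(m-2)}$. On each remaining $(m-1)$-simplex $\sigma$, alter $f_\Sigma$ by a sphere of degree $-b'(\sigma)$. The resulting map has degree zero on the boundary of every $m$-simplex, so it extends. Only finitely many models on a simplex are needed, independently of $T$. Hence $g$ can be chosen $C$-Lipschitz, and $g\psi$ is $C/T$-Lipschitz.

We have $g(\sigma)\subset\Delta(\sigma)$ for every $\sigma$. So the $i$-th coordinate of $g\psi$ vanishes outside the $3R$-neighbourhood of $Y_i$. For each $10R$-component $Z$ of $Y_i$, take the set of points within $3R$ of $Z$ at which this coordinate is positive. For fixed $i$ these sets are $4R$-separated. Since $g$ takes values in $\partial\Delta$, they form a cover of multiplicity at most $m$. Its Lebesgue number is at least $T/C$ and its mesh is at most $CT$. ∎

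## 4. Sparse skeleta of symmetric spaces

Let $NA$ be the solvable part of an Iwasawa decomposition; it acts simply transitively on $X$. Let $\mathfrak a^+$ be the closed positive chamber, and write $e^a=\exp a$. For $a\in\mathfrak a^+$ define
$$\varphi_a(go)=ge^ao\qquad(g\in NA).$$
This map moves every point by $|a|$. Its differential is the identity on $\mathfrak a$ and multiplies the root space $\mathfrak g_\alpha$ by $e^{-\alpha(a)}$. Thus $\varphi_a$ is $1$-Lipschitz. If $a$ is regular and $l>r$, then $\varphi_{ta}$ contracts $l$-volumes exponentially in $t$.

Let $\mathcal T'$ be the barycentric subdivision of $\mathcal T$, and let $P$ be its $k$-skeleton. Suppose that $\theta:P\to\partial X$ is $C$-Lipschitz on simplices for the Tits metric. The *push of length $\ell$ along $\theta$* is the homotopy $P\times[0,1]\to X$ that moves $x$ a distance $\ell$ along the ray to $\theta(x)$. By convexity it is $C\ell$-Lipschitz on each prism, for $\ell\ge1$.

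**Proposition 4.1.** *Let $k\le r-1$. For every large $T$ there is a homotopy $h:P\times[0,1]\to X$, starting at the inclusion and $CT$-Lipschitz on prisms, such that:*

1. *every unit ball meets $h(\tau\times[0,1])$ for at most $CT^r$ simplices $\tau$;*
2. *every ball of radius $T$ meets $h(\tau\times\{1\})$ for at most $C$ simplices $\tau$.*

*Proof.* Let $\xi^\pm$ be the chambers at infinity of $\exp(\pm\mathfrak a^+)o$. The chambers opposite to $\xi^+$ are the $u\xi^-$ with $u\in N$, and we identify them with $N$.

*Step 1: random chambers.* For each simplex $\sigma$ of $P$ fix $x_\sigma\in NA$ with $x_\sigma o\in\sigma$. Let $\eta_\sigma=x_\sigma u_\sigma\xi^-$, where the $u_\sigma$ are independent and uniform in the closed unit ball of $N$.

Define finite sets of chambers inductively, as in [LY]. For a vertex put $\mathcal C(\sigma)=\{\eta_\sigma\}$. Otherwise let $\mathcal C(\sigma)$ consist of all chambers of the apartments spanned by $\eta_\sigma$ and a chamber $\eta\in\mathcal C(\sigma')$, where $\sigma'$ runs over the proper faces of $\sigma$. Call the tuple $(\eta_\sigma)_{\sigma\subset\tau}$ *generic* if all pairs $\eta_\sigma,\eta$ occurring here are opposite and all chambers obtained are opposite to $\xi^+$.

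The generic tuples form an open $NA$-invariant set, and this set has full measure. Indeed, let $\eta$ be opposite to $\xi^+$. The apartments through $\eta$ are the translates $v\mathcal A$ of one of them by the unipotent radical of the stabilizer of $\eta$. As $v$ varies, $v^{-1}\xi^+$ parametrizes the open cell opposite to $\eta$. So for almost every $v$ it is opposite to every chamber of $\mathcal A$.

Each chamber of $\mathcal C(\tau)$ has the form $x_\tau u\xi^-$, where $u$ is one of boundedly many continuous $N$-equivariant functions of the generic tuple $(x_\tau^{-1}\eta_\sigma)_{\sigma\subset\tau}$. This tuple has uniformly bounded density, supported in a fixed compact set. Write its entries as $u_0,u_0u_1,u_0u_2,\dots$ and integrate first in $u_0$. By equivariance, the law of each $u$ has uniformly bounded density for the Haar measure of $N$.

Given $\varepsilon>0$, fix a compact set of generic tuples containing $(x_\tau^{-1}\eta_\sigma)_{\sigma\subset\tau}$ with probability at least $1-\varepsilon$, for every $\tau$. Call $\tau$ *good* if its tuple lies in this set. For good $\tau$, all the elements $u$ above lie in a fixed compact set $Q\subset N$.

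*Step 2: the homotopy.* Suppose that all simplices are good. We define $\theta:P\to\partial X$ by induction on dimension, uniformly Lipschitz on simplices, with $\theta(\sigma)\subset\bigcup\mathcal C(\sigma)$. Send a vertex $\sigma$ to the barycentre of $\eta_\sigma$.

In the inductive step $\partial\sigma$ has dimension at most $r-2$. Hence the image of $\theta(\partial\sigma)$ in the $(r-1)$-dimensional model chamber misses a ball of some definite radius $\varepsilon'$. Choose $p\in\eta_\sigma$ whose opposite type is the centre of this ball. Then $\theta(\partial\sigma)$ lies within $\pi-\varepsilon'$ of $p$. By the CAT(1) inequality, geodesic coning from $p$ is a uniformly Lipschitz extension. It stays in the apartments defining $\mathcal C(\sigma)$.

Let $h$ be the push of length $\ell=\mu T$ along $\theta$, where the constant $\mu$ is fixed below. The ray from $x\in\tau$ to $\theta(x)$ stays within a distance $D_0=D_0(Q)$ of a ray $s\mapsto x_\tau ue^{-sa}o$. Here $x_\tau u\xi^-\in\mathcal C(\tau)$, and $a\in\mathfrak a^+$ is a unit vector.

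For $y=go$ with $g\in NA$, let $F_y=\{ge^ao:|a|\le\ell\}$, a flat disc. Applying $\varphi_a$, we see that for $u\in Q$ and $a\in\mathfrak a^+$ with $|a|\le\ell$,
$$d(y,x_\tau ue^{-a}o)\le D\quad\Longrightarrow\quad d(x_\tau o,F_y)\le D+D_0.\tag{4.1}$$
The disc $F_y$ is covered by $C\ell^r$ unit balls. This proves assertion 1.

*Step 3: collisions.* Let $y$ be a vertex of $\mathcal T'$. Call $\tau$ a *candidate* for $y$ if $d(x_\tau o,F_y)\le3T$. Say that $\tau$ *hits* $y$ if its tuple is generic and
$$d(y,x_\tau ue^{-a}o)<2T$$
for some $x_\tau u\xi^-\in\mathcal C(\tau)$ and some $a\in\mathfrak a^+$ with $|a|=\ell$. Below, $\beta,\kappa>0$ depend only on $X$.

There are at most $C\ell^re^{3\beta T}$ candidates for $y$. Each hits $y$ with probability at most $Ce^{\beta T-\kappa\ell}$. To see this, write $x_\tau^{-1}y=u'e^{-a'}o$. A hit forces $|a-a'|<2T$, and then
$$u\in u'e^{-a'}\{v\in N:d(o,vo)<4T\}\,e^{a'}.$$
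The set in braces has measure at most $e^{O(T)}$. The conjugation multiplies its measure by $e^{-\chi(a')}$, where $\chi$ is the sum of the positive roots with multiplicity. Since $\chi(a')\ge\kappa\ell-O(T)$, the density bound of Step 1 gives the estimate.

*Step 4: the local lemma.* Fix $\mu\ge\max(3,8\beta/\kappa)$ and an integer $J>4\beta/\kappa$. We want to avoid two kinds of events: that a given simplex is not good, and that $J$ given pairwise disjoint candidates for a vertex $y$ all hit $y$.

The events of the first kind involving a given variable $u_\sigma$ have total probability at most $C\varepsilon$. Disjoint simplices depend on disjoint sets of variables. So the events of the second kind involving $u_\sigma$ have total probability at most
$$Ce^{\beta(\ell+3T)}\big(C\ell^re^{4\beta T-\kappa\ell}\big)^J,$$
which tends to zero as $T\to\infty$.

Each event involves at most $2^{k+1}J$ variables. Take $\varepsilon$ small and then $T$ large. The events sharing a variable with any given event now have total probability at most $1/4$. By the Lovász local lemma [AS, Lemma 5.1.1], with weights twice the probabilities, any finite family of the events can be avoided. The events are open subsets of a compact product, so all of them can be avoided at once.

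Make such a choice, and consider a ball of radius $T$. If $h(\tau\times\{1\})$ meets it, then $\tau$ hits a fixed vertex $y$ nearest to its centre, and $\tau$ is a candidate for $y$ by (4.1). No $J$ of these simplices are pairwise disjoint. Since $P$ has bounded degree, assertion 2 follows. ∎

## 5. Assouad–Nagata dimension of arithmetic lattices

Let $\mathbf G$ be a connected almost $\mathbb Q$-simple group of $\mathbb Q$-rank $q\ge1$, with symmetric space $X$. Let $\Gamma\subset\mathbf G(\mathbb Q)$ be arithmetic, and put $Y=\Gamma o$.

Fix a maximal $\mathbb Q$-split torus whose orbit through $o$ is a flat. Let $\alpha_1,\dots,\alpha_q$ be simple roots and $\mathfrak a_{\mathbb Q}^+$ the closed chamber. The ideal boundary $\Delta_0$ of $\exp(\mathfrak a^+_{\mathbb Q})o$ is a simplex. Its vertices $p_i$ are fixed by the standard maximal parabolic $\mathbb Q$-subgroups $\mathbf P_i$.

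The $\mathbf G(\mathbb Q)$-translates of $\Delta_0$ form the rational Tits building, which is $(q-2)$-connected by the Solomon–Tits theorem. By reduction theory [Bo] there is a finite set $F\subset\mathbf G(\mathbb Q)$ such that $\Gamma F\exp(\mathfrak a_{\mathbb Q}^+)o$ is coarsely dense in $X$. We recall two further standard facts, with their short proof.

**Lemma 5.1.** *Given $D$ and a finite set $F'\subset\mathbf G(\mathbb Q)$, there is $C$ such that for all $g,g'\in\Gamma F'$ and $a,a'\in\mathfrak a^+_{\mathbb Q}$:*

1. *$d(ge^ao,Y)\ge|a|/C-C$;*
2. *if $d(ge^ao,g'e^{a'}o)\le D$, then $|a-a'|\le C$, and $gp_i=g'p_i$ whenever $\alpha_i(a)\ge C$.*

*Proof.* Let $v_i$ be the wedge of a rational basis of the Lie algebra of the unipotent radical of $\mathbf P_i$. Its line has stabilizer $\mathbf P_i$, and its weight $\chi_i$ is a positive multiple of the $i$-th fundamental weight. In the module generated by $v_i$, all other weights are at most $\chi_i-\alpha_i$ on $\mathfrak a_{\mathbb Q}^+$. The vectors $gv_i$ and $g^{-1}g'v_i$ are nonzero and have bounded denominators.

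(1) Let $d(ge^ao,\gamma o)=s$ with $\gamma\in\Gamma$. Then $\gamma^{-1}g=be^{-a}$ with $\|b\|\le Ce^{Cs}$. Applying this to $v_i$ gives $\chi_i(a)\le Cs+C$ for every $i$.

(2) Here $g^{-1}g'=e^abe^{-a'}$ with $b$ bounded. Applying this to $v_i$ gives $\chi_i(a-a')\ge-C$. By symmetry, $|a-a'|\le C$. The components of $g^{-1}g'v_i$ of weight other than $\chi_i$ are then $O(e^{-\alpha_i(a)})$. They have bounded denominators, so they vanish when $\alpha_i(a)$ is large. In that case $g^{-1}g'\in\mathbf P_i$. ∎

**Lemma 5.2.** *Let $P$ be the $k$-skeleton of $\mathcal T'$, with $k\le q-1$. For every large $T$ there is a homotopy $h':P\times[0,1]\to X$, $CT$-Lipschitz on prisms, from the inclusion to a map whose image is at distance at least $2T$ from $Y$.*

*Proof.* For each vertex $v$ choose $g_v\in\Gamma F$ and $a_v\in\mathfrak a^+_{\mathbb Q}$ with $g_ve^{a_v}o$ at bounded distance from $v$. Choose $i(v)$ maximizing $\alpha_i(a_v)$. Label $v$ by $(g_v,i(v))$, and put $\theta(v)=g_vp_{i(v)}$.

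Order the vertices. Using $(q-2)$-connectedness, extend $\theta$ inductively to a piecewise linear map from $P$ to the rational building. Extend simplicially whenever the images of the vertices span a simplex. Since $\Gamma$ acts freely on tuples of labels, we can make the extension over a simplex depend only on its ordered tuple of labels, and $\Gamma$-equivariantly.

If a simplex $\tau$ has a vertex $v$ with $|a_v|$ sufficiently large, Lemma 5.1(2) shows that $\theta$ maps $\tau$ simplicially into $g_v\Delta_0$. For the other simplices, the elements $g_v^{-1}g_{v'}$ lie in a bounded, hence finite, subset of $F^{-1}\Gamma F$. Their tuples of labels therefore fall into finitely many $\Gamma$-orbits.

It follows that $\theta$ is uniformly Lipschitz on simplices. It also follows that there is a finite set $F'$ such that each $x\in P$ is at bounded distance from a point $ge^ao$ with
$$g\in\Gamma F',\qquad a\in\mathfrak a^+_{\mathbb Q},\qquad\theta(x)\in g\Delta_0.$$
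The ray from $x$ to $\theta(x)$ then stays at bounded distance from $s\mapsto ge^{a+sa'}o$, for some unit vector $a'\in\mathfrak a^+_{\mathbb Q}$. We have $|a+sa'|\ge s$. By Lemma 5.1(1), a push of length $CT$ along $\theta$ has the required property. ∎

**Theorem 5.3.** *With the metric induced from $X$, $\operatorname{asdim}_{AN}(\Gamma o)\le n-q$.*

*Proof.* Assume first that $n-q>r$. By Theorem 2.3, $\operatorname{asdim}_{AN}Y\le n$. By Proposition 3.2 it suffices to show that $(Y,1)$ is $m$-reducible for $n-q<m\le n$. We do this with $M=T^{C}$.

For (a), order the vertices of $\Sigma$ and map its simplices by iterated geodesic coning on the points $y_v$. This map is $CT$-Lipschitz on simplices. Compose it with $\varphi_{Ta/2}$, for a fixed regular unit vector $a$. Since $m-1>r$, the $(m-1)$-simplices now have volume at most $CT^{m-1}e^{-T/C}$. This is less than any fixed negative power of $T$ when $T$ is large.

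For (b), put $k=n-m\le q-1\le r-1$. The cocycle $c$ is Poincaré dual to a locally finite $k$-cycle $\zeta$ of dual cells. We regard $\zeta$ as a cycle in $P$ with coefficients $0,\pm1$.

A homotopy $h$ of the inclusion of $P$ that is $CT$-Lipschitz on prisms has a simplicial approximation to $\mathcal T'$, after each prism is subdivided into at most $T^C$ simplices. Let $h^\#\tau$ and $h_1^\#\tau$ be the resulting images of $\tau\times[0,1]$ and $\tau\times\{1\}$. These chains have $\ell^1$ norm at most $T^C$, and lie at bounded distance from the corresponding images under $h$. For a cycle $z$ we have $\partial h^\#z=h_1^\#z-z$.

Take $h'$ from Lemma 5.2, and choose $C_1$ so that $h'^\#\tau$ lies within $C_1T$ of $\tau$ for all $\tau$. Take $h$ from Proposition 4.1, applied with radius $2C_1T$. Put
$$V=h^\#\zeta+h'^\#h_1^\#\zeta,\qquad\text{so that}\qquad\partial V=h_1'^\#h_1^\#\zeta-\zeta.$$
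The coefficients of $h^\#\zeta$ are at most $T^C$, by Proposition 4.1(1). By Proposition 4.1(2), the part of $h_1^\#\zeta$ within $C_1T$ of any simplex has $\ell^1$ norm at most $T^C$. So all coefficients of $V$ are at most $T^C$. Moreover $V$ lies within $CT$ of $\zeta$, and $h_1'^\#h_1^\#\zeta$ lies at distance at least $2T-C$ from $Y$.

By acyclic carriers, subdivision of dual cells has a left inverse chain map, carried by the dual cells and equivariant for the cocompact lattice. Apply it to $V$ and dualize. Up to sign, we obtain the primitive on $\Omega_T$ required in (b).

It remains to treat the case $n-q\le r$. We always have $n-r\ge r\ge q$, and $n-r=r$ only for a product of hyperbolic planes. So in this case $X=(\mathbb H^2)^r$ and $\mathbf G$ is $\mathbb Q$-split. As $\mathbf G$ is almost $\mathbb Q$-simple, $r=1$, and we may assume that $\Gamma$ is free.

Identify $Y$ with the vertices of a Cayley tree. The tree segment $[x,y]$ has hyperbolic diameter at most $Cd(x,y)$. Indeed, take the hyperbolic geodesic from $x$ to $y$, and replace each excursion into a cusp horoball by a horocyclic arc. This gives a path in the thick part of diameter at most $3d(x,y)$. Any such path passes near every vertex of $[x,y]$.

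Root the tree, and call the root a *mark* of generation $0$. On each ray leading away from the root from a mark $v$, make the first vertex at hyperbolic distance greater than $s$ from $v$ a mark of the next generation. Give each vertex the generation of the last mark on its path from the root, and colour by parity.

If $d(x,y)<s/C$, then $[x,y]$ contains no two consecutive marks. If $x$ and $y$ also have the same colour, they therefore have the same generation and descend from the same mark of the previous generation (or from the root, in generation $0$). So the $s/C$-components of each colour have diameter at most $4s+C$. Hence $\operatorname{asdim}_{AN}Y\le1=n-q$. ∎

## 6. Assouad–Nagata dimension of rank one lattices

Let $X$ have rank one, scaled so that its maximal curvature is $-1$. Let $\Gamma$ be a torsion-free non-uniform lattice. By [GR] there is an invariant family of uniformly separated horoballs whose complement $X_0$ is $\Gamma$-cocompact.

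Take $o\in X_0$, $Y=\Gamma o$ and $\rho=e^{d(\cdot,Y)}$. Inside a horoball, $\log\rho$ equals the depth up to a bounded error. The first lemma says that $d_\rho$ recovers the word metric.

**Lemma 6.1.** *The geodesic from $o$ to $\gamma o$ has $d_\rho$-length at most $C|\gamma|$. Conversely, $|\gamma|\le Cd_\rho(o,\gamma o)$.*

*Proof.* Join $o$ to $\gamma o$ by a path of length at most $C|\gamma|$ at bounded distance from $Y$. Its image under the orthogonal projection $\pi$ to the geodesic line covers the segment. At a point $x$ of the path,
$$\|d\pi\|\le1/\cosh d(x,\pi x)\qquad\text{and}\qquad\rho(\pi x)\le Ce^{d(x,\pi x)}.$$
Integration gives the first claim.

Let $p:X\to X_0$ be the retraction along the geodesics issuing from the centres of the horoballs. If $d(x,x')\le1$, then $px$ and $px'$ are joined in $X_0$ by a path of length at most $C\rho(x)$. Near $X_0$ this follows from cocompactness. At depth $t$, move $x'$ to the horosphere through $x$. Join the two points there by a path of bounded length tangent to the bracket-generating distribution of the simple root. The map $p$ stretches such a path by $e^t$. Cutting any path from $o$ to $\gamma o$ into unit pieces gives the second claim. ∎

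**Lemma 6.2.** *Each $n$-simplex $\tau$ of $\mathcal T$ is the origin of an infinite path in the dual graph, in such a way that:*

1. *each edge is used at most $C$ times by all the paths together;*
2. *the part of the path between $\tau$ and a point $x$ has $d_\rho$-length at most $C(\max_\tau\rho+\rho(x))$.*

*Proof.* Let $t_B$ be the point of a horoball $B$ nearest to $o$. We first show that every $y\in Y$ is at bounded distance from some $t_B$. By cocompactness $y$ is at bounded distance from two distinct horoballs $B$ and $B'$. By hyperbolicity and convexity, $[y,o]$ stays near $B$ for time $d(y,t_B)-C$, and likewise for $B'$. Bounded neighbourhoods of $B$ and $B'$ have uniformly bounded intersection, so one of the two times is bounded.

Fix a large $\ell$, and call an $n$-simplex *deep* if it lies at depth greater than $\ell$. The flow that decreases depth by $\ell$ is injective and multiplies volume by at least $e^\ell$. So the image of any $s$ deep simplices meets at least $2s$ simplices of dimension $n$. By Hall's theorem there are two injections $f_0,f_1$, with disjoint images, sending each deep simplex to an $n$-simplex that meets its image under the flow.

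From $\tau$ follow $\tau,f_1\tau,f_0f_1\tau,f_0^2f_1\tau,\dots$ until the simplex is no longer deep, joining consecutive terms by paths of bounded length. Each simplex is a non-initial term of at most one such sequence. From the last term go to a nearby point $t_B$. Then follow, in the dual graph, the ray from $t_B$ to the centre of $B$.

Each horoball is used boundedly many times, which gives (1). The depth decreases linearly on the first part of the path and increases linearly on the last, which gives (2). ∎

**Theorem 6.3.** *With a word metric, $\operatorname{asdim}_{AN}\Gamma\le n-1$.*

*Proof.* For $n=2$ the group is free, so let $n\ge3$. The group $\Gamma$ is hyperbolic relative to virtually nilpotent subgroups [Fa], and these have finite Assouad–Nagata dimension by Theorem 2.3. A relatively hyperbolic group has finite Assouad–Nagata dimension when its peripheral subgroups do [Hu, Corollary 3]. By Lemma 6.1 and Proposition 3.2, it suffices to show that $(Y,\rho)$ is $m$-reducible for all $m\ge n$. We take $M$ constant.

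For (a), use iterated geodesic cones. By Lemma 6.1 the edges have $d_\rho$-length $O(T/A_0)$. Each simplex lies at bounded distance from its edges, so $\rho=O(T/A_0)$ on it. Geodesic simplices of a given dimension $l\ge2$ have uniformly bounded volume [IY]. Since $m-1\ge2$, all of (a) holds once $A_0$ is large.

Condition (b) is trivial for $m>n$. For $m=n$, regard the paths of Lemma 6.2 as $(n-1)$-cochains, and add them with coefficients $c(\tau)$ over all $\tau\subset\Omega_T$. Up to sign this is a primitive of $c$ on $\Omega_T$. The two assertions of the lemma give the bounds on its norm and support. ∎

Now let $\Gamma$ be any lattice in a connected centreless semisimple group without compact factors. Virtually, it is a product of irreducible lattices. By Margulis [Ma], a non-uniform factor of higher rank is commensurable with a group as in Section 5. The *$\mathbb Q$-rank* $q(\Gamma)$ is the sum over the factors of the following numbers: $0$ for a cocompact factor, $1$ for a non-uniform factor of rank one, and $\operatorname{rank}_{\mathbb Q}\mathbf G$ for the others.

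**Corollary 6.4.** *We have $\operatorname{asdim}_{AN}\Gamma\le\dim X-q(\Gamma)$. Moreover, a subgroup of finite index acts freely and cocompactly on a contractible polyhedron $Z_\Gamma$ whose compactly supported cohomology is nonzero exactly in degree $\dim X-q(\Gamma)$.*

*Proof.* Irreducible lattices of higher rank are undistorted [LMR]. So the bound follows from Theorems 2.3, 5.3 and 6.3 by taking products.

For $Z_\Gamma$ take the product, over the factors, of the symmetric space, the space $X_0$, or the Borel–Serre bordification [BS1], respectively. Each has free abelian compactly supported cohomology, concentrated in the required degree. ∎

## 7. Assouad–Nagata dimension of subgroups of finite covolume

A closed subgroup $H\subset G$ has *finite covolume* if $G/H$ carries a finite invariant measure. Classical structure theory attaches a semisimple lattice to such a subgroup.

**Lemma 7.1.** *Let $H$ have finite covolume in a connected Lie group $G$. There is a quotient $\pi:G\to L$, with $L$ centreless semisimple without compact factors (possibly trivial), such that $\Gamma=\pi(H)$ is a lattice and $H$ is cocompact in $\pi^{-1}(\Gamma)$.*

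*Proof.* Let $R$ be the radical of $G$, and let $G_1$ be the identity component of $\overline{HR}$. Let $Z$ be the kernel of the action of $H$ on $\mathfrak h/\operatorname{rad}\mathfrak h$. Then $Z^0$ is solvable, and $H^0Z$ has finite index in $H$.

By Auslander's theorem [Ra, Theorem 8.24], $\overline{ZR}$ has solvable identity component. The image of $H^0$ is semisimple and dense in the identity component of $\overline{HR}/\overline{ZR}$. A dense connected Lie subgroup contains the derived group. Therefore $\mathfrak g_1=\mathfrak h+\operatorname{rad}\mathfrak g_1$.

Thus the radical of $G_1$ acts transitively on $\overline{HR}/H$, preserving a finite measure. A homogeneous space of a connected solvable group with a finite invariant measure is compact [Ra, Theorem 3.1]. So $H$ is cocompact in $\overline{HR}$.

Now divide $G$ by $R$, and then by the compact factors. By Borel density, the identity component of the image of $\overline{HR}$ is normal. Dividing by it gives a lattice in a semisimple group without compact factors. This lattice contains a finite-index subgroup of the centre and projects to a lattice in the adjoint group [Ra, Chapter V]. ∎

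**Definition 7.2.** The *$\mathbb Q$-rank* of $H$ is $q(H)=q(\Gamma)$.

It vanishes exactly when $H$ is cocompact. The next theorem, our main result, shows in particular that it does not depend on $\pi$.

**Theorem 7.3.** *Let $G$ be a connected Lie group, $K$ a maximal compact subgroup and $H$ a closed subgroup of finite covolume. Then $H$ is compactly generated and, with a word metric,*
$$\operatorname{asdim}_{AN}H=\operatorname{asdim}H=\dim(G/K)-q(H).$$

*Proof.* By Lemma 7.1 we may assume that $H=\pi^{-1}(\Gamma)$. After passing to finite index, $\Gamma$ acts on $Z_\Gamma$ as in Corollary 6.4. Both $\Gamma$ and the component group of $\ker\pi$ are finitely generated, so $H$ is compactly generated.

Let $K_L\supset\pi(K)$ be maximal compact in $L$. Put $X=L/K_L$ and $G'=\pi^{-1}(K_L)$. Since $G/G'=X$ is simply connected, $G'$ is connected. Hence $G'/K\cong\mathbb R^p$, with $p=\dim(G/K)-\dim X$.

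*Lower bound.* Pull back the bundle $G/K\to X$ along an equivariant map $Z_\Gamma\to X$. The total space is homeomorphic to $Z_\Gamma\times\mathbb R^p$, and $H$ acts on it properly and cocompactly. Its compactly supported cohomology is nonzero exactly in degree $\dim(G/K)-q(H)$. Apply Lemma 2.4.

*Upper bound.* After dividing by a compact normal torus, we may assume that the nilradical of $G$ is simply connected. Let $\mathfrak l$ be the ideal of a Levi subalgebra that maps isomorphically onto the Lie algebra of $L$, and let $\widetilde L$ be the corresponding connected subgroup.

Let $\mathfrak e$ be the subalgebra of the nilradical generated by $[\mathfrak l,\operatorname{rad}\mathfrak g]$. It is an ideal, because $\mathfrak g$ is the sum of $\mathfrak l$, the centralizer of $\mathfrak l$, and $[\mathfrak l,\operatorname{rad}\mathfrak g]$. Put $E=\exp\mathfrak e$.

By Borel density, each nontrivial irreducible $\mathfrak l$-module is irreducible and unbounded under the lattice $H\cap\widetilde L$ of $\widetilde L$. By Lemma 2.5(1), $\mathfrak e$ is generated by vectors contracted by $H$.

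On the other hand, $E$ lies in the exponential radical of $G$. On that subgroup the length in $G$ is comparable to the logarithm of the intrinsic length [Co, §6]. Thus $|\exp v|_H\ge C^{-1}\log\|v\|-C$ on $\mathfrak e$, and Lemma 2.5(3) gives
$$\operatorname{asdim}_{AN}(E,d_H)\le\dim E.$$
Dividing $G$ by $E$ lowers $\dim(G/K)$ by $\dim E$. By Proposition 2.2(3), we may therefore assume that $E=1$.

Then $\mathfrak g=\mathfrak l\oplus\ker d\pi$, and $\ker\pi$ commutes with $\widetilde L$. Let $B\subset\widetilde L$ be the lift of the Iwasawa subgroup $NA$. Multiplication $B\times G'\to G$ is a diffeomorphism.

The retraction $bg'\mapsto g'$ is coarsely Lipschitz. Indeed, write $g'=zg_0$ with $z\in\ker\pi$ and $g_0$ bounded. For bounded $s\in G$, write $g_0s=b_1g_1$ with $b_1\in B$ and $g_1\in G'$ bounded. Then $bg's=bb_1\cdot zg_1$, and $zg_1$ is at bounded distance from $g'$ in $G'$.

So $G'$ is undistorted in $G$. Its cocompact subgroup $\ker\pi$ is then undistorted in $G$, and hence in $H$. By Theorem 2.3, $\operatorname{asdim}_{AN}(\ker\pi,d_H)=p$. Proposition 2.2(3) and Corollary 6.4 give
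$$\operatorname{asdim}_{AN}H\le p+\dim X-q(\Gamma)=\dim(G/K)-q(H).\qquad∎$$

**Corollary 7.4.** *Let $\Gamma$ be a virtually torsion-free lattice in a connected Lie group. Then $\operatorname{asdim}_{AN}\Gamma=\operatorname{vcd}\Gamma$. For some $0<\alpha\le1$, the space $(\Gamma,d_\Gamma^\alpha)$ has a bi-Lipschitz embedding into a product of $\operatorname{vcd}\Gamma+1$ trees.*

*Proof.* The cohomology computed in the lower bound shows that $\operatorname{vcd}\Gamma=\dim(G/K)-q(\Gamma)$. The embedding is given by [LS, Theorem 1.3]. ∎

Theorem 5.3 concerns the metric induced from $X$, and for this reason it also applies when there are finite places.

**Theorem 7.5.** *Let $\mathbf G$ be a linear algebraic group over a number field $k$, with unipotent radical $\mathbf U$. Let $S$ be a finite set of places containing the archimedean ones. If $\Gamma\subset\mathbf G(k)$ is $S$-arithmetic and finitely generated, then*
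$$\operatorname{asdim}_{AN}\Gamma=\operatorname{asdim}\Gamma=[k:\mathbb Q]\dim\mathbf U+\operatorname{vcd}\big(\Gamma/(\Gamma\cap\mathbf U(k))\big).$$

*Proof.* Suppose first that $\mathbf G$ is simply connected and absolutely almost simple, of $k$-rank $q$. Let $X$ be its symmetric space, and let $\mathcal B$ be the product of its buildings at the finite places of $S$. By [BS2], $\Gamma$ is virtually a duality group with a finite classifying space, of dimension $\dim X+\dim\mathcal B-q$. Also $\operatorname{asdim}_{AN}\mathcal B=\dim\mathcal B$ [LS].

We claim that $\operatorname{asdim}_{AN}\Gamma\le\operatorname{vcd}\Gamma$. If $q=0$, this holds because $\Gamma$ is cocompact on $X\times\mathcal B$. If $\mathcal B$ is a point, it is Corollary 7.4.

Otherwise the total rank is at least two, and $\Gamma$ is undistorted in $X\times\mathcal B$ [LMR]. By strong approximation $\Gamma$ acts cocompactly on $\mathcal B$. So the preimage of a ball of radius $s$ under the orbit map lies within $Cs$ of a coset of a vertex stabilizer. This stabilizer is arithmetic, and its metric is quasi-isometric to the one induced from $X$. The claim follows from Theorem 5.3 and Proposition 2.2(2).

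In general, after passing to finite index, $\Gamma=(\Gamma\cap\mathbf U(k))\rtimes\Lambda$. Here $\Lambda$ is a torsion-free product of a free abelian group and groups of the kind just treated, over finite extensions of $k$. Hence $\operatorname{asdim}_{AN}\Lambda\le\operatorname{cd}\Lambda$.

The group $\Gamma$ is a cocompact lattice in $H=\prod_{v\in S}U_v\rtimes\Lambda$, where $U_v=\mathbf U(k_v)$. Let $U_\infty$ be the product of the archimedean factors. The closed subgroup $U_\infty\rtimes\Lambda$ acts properly and cocompactly on $U_\infty\times Z_\Lambda$, where $Z_\Lambda$ is the universal cover of a finite classifying space. Lemma 2.4 gives the lower bound.

The Zariski closure of $\Lambda$ is reductive, so each $\mathfrak u_v$ is a semisimple $\Lambda$-module. Let $\mathfrak e_v$ be the subalgebra generated by the vectors contracted by $\Lambda$, and put $E_v=\exp\mathfrak e_v$. By Lemma 2.5(1), $\mathfrak e_v$ contains the unbounded irreducible summands. The bracket of a contracted vector with a vector of bounded orbit is contracted. So $\mathfrak e_v$ is an ideal, and $\Lambda$ acts boundedly on $\mathfrak u_v/\mathfrak e_v$.

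By Lemma 2.5(2) and submultiplicativity of matrix norms, $|\exp u|_H$ is comparable to $\log(2+\|u\|)$ on $E=\prod E_v$, up to additive constants.

If $v$ is finite, $U_v/E_v$ is an increasing union of $\Lambda$-invariant compact open subgroups. Compact generation of $H$ then forces $E_v=U_v$. By the Campbell–Hausdorff formula, the elements of $U_v$ of length at most $s$ generate a subgroup of diameter $O(s)$. So $(U_v,d_H)$ has dimension $0$. With Lemma 2.5(3) we get $\operatorname{asdim}_{AN}(E,d_H)\le\dim(E\cap U_\infty)$.

Finally $H/E=V\rtimes\Lambda$, where $V=U_\infty/(E\cap U_\infty)$. The group $\Lambda$ preserves a left-invariant Riemannian metric on $V$, so $H/E$ is quasi-isometric to $V\times\Lambda$. Proposition 2.2(3) gives $\operatorname{asdim}_{AN}H\le\dim U_\infty+\operatorname{cd}\Lambda$. ∎

For example, $SL_n(\mathbb Z[1/p])$ has Assouad–Nagata dimension $(n-1)(n+2)/2$.

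We end by showing that Theorem 7.3 does not extend to all compactly generated closed subgroups. The example combines the relation between length in fibre products and area [OS] with the cube argument used for wreath products in [BDL].

**Example 7.6.** Let $F$ be free on $a,b$. Let $\Pi\subset F\times F$ consist of the pairs with the same image in $\mathbb Z^2$. It is generated by $(a,a)$, $(b,b)$ and $([a,b],1)$. It is a discrete subgroup of $SL_2(\mathbb R)^2$, of asymptotic and cohomological dimension $2$. We claim that $\operatorname{asdim}_{AN}\Pi=\infty$.

Fix $k$ and $m$. Put $c_i=a^{i\ell}[a^\ell,b^\ell]a^{-i\ell}$, and for $x\in\{0,\dots,m\}^k$ put $g_x=(c_1^{x_1}\cdots c_k^{x_k},1)$.

A word of length $s$ representing $(u,1)$ expresses $u$ as a product of at most $s$ conjugates of $[a,b]^{\pm1}$. The loops $c_i$ bound squares of area $\ell^2$ with disjoint interiors. Counting winding numbers gives $d(g_x,g_y)\ge\ell^2\|x-y\|_1$.

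Conversely, expanding the square row by row shows that $([a^\ell,b^\ell],1)$ has length $O(\ell^2)$. Conjugation by a diagonal element $(u,u)$ costs at most $2|u|$. So adjacent $x,y$ satisfy $d(g_x,g_y)\le C\ell^2+Ck^2m\ell$.

Taking $\ell$ large, we find in $\Pi$ rescaled copies of arbitrarily large $k$-dimensional grids, with uniformly bounded distortion. The Lebesgue covering theorem gives $\operatorname{asdim}_{AN}\Pi\ge k$ for every $k$.
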